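\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}^n}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[$W^{2,1}$-estimates for $k$-Hessian equations]{$W^{2,1}$-estimates and singular sets for $k$-Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every admissible viscosity solution of $\sigma_k(D^2u)=f$, with $f$ positive and $C^{1,1}$, has its Hessian locally in $L\log L$, is classical outside a closed set of zero $(n-1)$-dimensional measure, and is classical everywhere if $\Delta u\in L^{k(k-1)/2}_{loc}$. No convexity is assumed, and for $k\ge3$ both the dimension and the exponent are optimal. As in the work of Lin \cite{L} and Yu \cite{Y}, we first prove a potential estimate for a linear operator, and then use it to control the set where the Hessian is large.
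\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $\sigma_k(M)$ be the $k$-th elementary symmetric function of the eigenvalues of a symmetric $n\times n$ matrix $M$, where $2\le k\le n$. We study admissible viscosity solutions of
\begin{equation}\label{eq}
\sigma_k(D^2u)=f,\qquad f\in C^{1,1},\quad f\ge f_0>0.
\end{equation}
The \textit{singular set} $\Sigma$ of $u$ consists of the points that have no neighborhood in which $u$ is $C^2$. For $k\ge 3$ it can be nonempty even when $f=1$, by the examples of Pogorelov \cite{P} and Urbas \cite{U1}. When $k=n$, Mooney \cite{M1,M2} determined how large it can be:

\begin{thm}[Mooney]\label{mooney}
If $u$ is a convex solution of $\det D^2u=1$, then $\HH^{n-1}(\Sigma)=0$, and $|D^2u|\log^{\epsilon}(2+|D^2u|)$ is locally integrable for some $\epsilon=\epsilon(n)>0$.
\end{thm}

The proof of this theorem is convex geometry. A singular point lies on a segment along which $u$ is affine. The sections of $u$ there are long and thin, and this forces $D^2u$ to concentrate. Recently Hu \cite{H} obtained sharp Hausdorff bounds for the singular set of \textit{convex} solutions when $k<n$, and showed that their Hessians have no singular part. As noted in \cite[Section 10.3]{H}, that argument does not bound the distribution function of the Hessian.

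The natural solutions of \eqref{eq}, however, are not convex when $k<n$. They have neither supporting planes nor convex sections. If they are known to be twice differentiable almost everywhere, as for $k>n/2$ \cite{CT}, then Savin's small perturbation theorem \cite{S} gives $|\Sigma|=0$. This says nothing about the dimension of $\Sigma$.

The lack of convexity also affects a second question: how much integrability of $D^2u$ rules out singularities? Pogorelov's example belongs to $W^{2,p}$ for all $p<k(k-1)/2$. In the other direction, Urbas proved that $W^{2,p}$ solutions are classical if $p>kn/2$ \cite{U2}, and then if $p>k(n-1)/2$ \cite{U3}. The two exponents agree for $k=n$, where the endpoint was settled by Collins and Mooney \cite{CM}. For $k<n$ they leave a gap, which grows with the dimension.

In this paper we answer both questions for all admissible solutions. A constant is called \textit{universal} if it depends only on $n$, $k$, $f_0$, and upper bounds for $\|f\|_{C^{1,1}(B_2)}$ and $\|u\|_{L^\infty(B_2)}$.

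\begin{thm}\label{main1}
Let $u\in C(\overline{B}_2)$ be an admissible solution of \eqref{eq} in $B_2$. Then $u\in W^{2,1}(B_{1/2})$, and for a universal constant $C$,
\begin{equation}\label{mainest}
\int_{B_{1/2}}|D^2u|\log(2+|D^2u|)\,dx+\int_{B_{1/2}}\frac{dx}{\dist(x,\Sigma)}\le C.
\end{equation}
Moreover $\HH^{n-1}(\Sigma)=0$.
\end{thm}

\begin{thm}\label{main2}
Let $u$ be an admissible solution of \eqref{eq} in an open set $\Omega\subset\R$.
\begin{enumerate}
\item[(a)] If $x_0\in\Sigma$ and $\overline{B}_s(x_0)\subset\Omega$, then
$$\HH^{n-k+1}(\Sigma\cap B_s(x_0))\ge c(n,k)\,s^{n-k+1}.$$
\item[(b)] If $\Delta u\in L^{k(k-1)/2}_{loc}(\Omega)$, then $\Sigma=\emptyset$.
\end{enumerate}
\end{thm}

The definition of admissible solutions is in Section 2. Away from $\Sigma$, Schauder theory shows that $u$ is smooth if $f$ is.

For $k\ge 3$ the dimensions and the exponent in these theorems cannot be improved. Indeed, a convex solution of $\det D^2u=1$ in a ball of $\mathbb{R}^k$, viewed as a function of $n$ variables, solves \eqref{eq}. Pogorelov's example $|(x_1,\dots,x_{k-1})|^{2-2/k}h(x_k)$ then has a singular set of dimension $n-k+1$, and lies in $W^{2,p}$ for every $p<k(k-1)/2$. The example in \cite{M2} gives a singular set of dimension $n-1$, and shows that \eqref{mainest} fails if the logarithm is raised to a large power. We do not determine the best power. The power $1$ improves on Theorem \ref{mooney} even for $k=n$, although \cite{M2} allows rougher right-hand sides.

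We record two consequences.

\begin{cor}\label{cor1}
Let $u$ be a smooth admissible solution of \eqref{eq} in $B_2$. Then $\|D^2u\|_{L^\infty(B_{1/2})}\le C$, where $C$ depends only on the universal quantities and on an upper bound for $\|\Delta u\|_{L^{k(k-1)/2}(B_2)}$.
\end{cor}

\begin{cor}\label{cor2}
If $k=2$, then $\Sigma=\emptyset$ in every dimension, and the constant in Corollary \ref{cor1} is universal.
\end{cor}

For $f=1$, Corollary \ref{cor2} is due to Warren and Yuan \cite{WY} when $n=3$, and to Shankar and Yuan \cite{SY} when $n=4$. The quadratic equation is being studied intensively, and we make no claim of priority for this corollary in higher dimensions. Our concern is the range $k\ge3$, where singularities do occur.

In outline, our strategy resembles Lin's proof of the $W^{2,\epsilon}$-estimate \cite{L}, in the form in which Yu \cite{Y} adapted it to nonlocal equations. There the envelope is too poorly understood to be used, and it is bypassed. One rewrites the problem as a linear equation with no regularity on the coefficients, and bounds the potentials of that operator from below, as in \cite{E,FS}. Comparing this with an upper bound controls the superlevel sets of the Hessian.

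We bypass the geometry of sections in a similar way. Let $w$ have the boundary values of $u$ on $\partial B_1$ and solve $\sigma_k(D^2w)=f_0/2$. Then $v=w-u$ is a potential for a linear operator. This operator is far from uniformly elliptic, but it is in divergence and nondivergence form at once, and its trace is integrable. That is enough for the potential estimate
$$\int_{B_{3/4}}\frac{dx}{v}\le C.$$
The competing bound is the Pogorelov-type estimate of Chou and Wang \cite{CW}, which shows that $D^2u$ can be large only where $v$ is small. Together they give Theorem \ref{main1}. It turns out that $\Sigma\cap B_1$ is exactly the zero set of $v$. Hence $\Sigma$ inherits a maximum principle, and an ABP-type argument on $\Sigma$ itself gives Theorem \ref{main2}.

Several ideas are borrowed. Testing with $1/v$ is Moser's device \cite{Mo}. Mooney \cite{M3} obtained regularity of convex solutions for $k=2$ by finding a barrier for the estimate of \cite{CW}. The sliding of paraboloids follows \cite{S}; see \cite{Sa} for related arguments on closed sets. The comparison of $u$ with its mollifications is in the spirit of \cite{U2} and \cite{BD}.

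Section 2 contains the definitions and the known results that we use. Section 3 is devoted to the potential estimate. We prove Theorem \ref{main1} in Section 4, and Theorem \ref{main2} and the corollaries in Section 5.

\section{Preliminaries}
Let $\Gamma_k=\{M:\sigma_l(M)>0\text{ for }1\le l\le k\}$, and put $\sigma_0=1$. A $C^2$ function is \textit{admissible} if its Hessian lies in $\Gamma_k$ at every point.

\begin{defi}\label{visc}
A continuous function $u$ is an \textit{admissible solution} of \eqref{eq} if the following holds for every $\phi\in C^2$. At a local maximum of $u-\phi$, one has $D^2\phi\in\Gamma_k$ and $\sigma_k(D^2\phi)\ge f$. At a local minimum of $u-\phi$, either $D^2\phi\notin\Gamma_k$ or $\sigma_k(D^2\phi)\le f$.
\end{defi}

This is the usual notion of viscosity solution \cite{U1,T}, and it is stable under locally uniform limits. The equation is preserved by the rescaling $r^{-2}u(x_0+rx)$, with right-hand side $f(x_0+rx)$.

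We use the following standard facts, for which we refer to \cite{CNS,W}.
\begin{enumerate}
\item[(F1)] $\Gamma_k$ is an open convex cone. It is the component of $\{\sigma_k>0\}$ containing $I$, and it contains all nonnegative matrices of rank at least $k$.
\item[(F2)] $\sigma_k^{1/k}$ is concave on $\Gamma_k$. If $M\in\Gamma_k$ and $N\in\overline{\Gamma}_k$, then $M+N\in\Gamma_k$ and $\sigma_l(M+N)\ge\sigma_l(M)$ for $l\le k$.
\item[(F3)] For $M\in\Gamma_k$ and $1\le l\le k$, the matrix $\sigma_l^{ij}(M)=\partial\sigma_l/\partial M_{ij}$ is positive definite, with trace $(n-l+1)\sigma_{l-1}(M)$. For every smooth $U$ one has $\partial_i\big(\sigma_l^{ij}(D^2U)\big)=0$.
\item[(F4)] $|M|\le\tr M$ for $M\in\Gamma_k$, because $(\tr M)^2-|M|^2=2\sigma_2(M)>0$.
\end{enumerate}

The next bound is due to Trudinger and Wang \cite{TW}. We include the short proof.

\begin{prop}\label{mass}
If $U$ is smooth and admissible in $B_1$, then for $r<1$ and $l\le k$,
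$$\int_{B_r}\sigma_l(D^2U)\le C(n,r)\|U\|_{L^\infty(B_1)}^l.$$
\end{prop}

\begin{proof}
Let $r<r'<1$, and let $\eta\in C_c^\infty(B_{r'})$ be nonnegative and equal to $1$ in $B_r$. By homogeneity and (F3),
$$l\int\eta\,\sigma_l(D^2U)=\int\eta\,\sigma_l^{ij}U_{ij}=\int U\sigma_l^{ij}\eta_{ij}\le C\|U\|_{L^\infty(B_1)}\int_{B_{r'}}\sigma_{l-1}(D^2U).$$
Now use induction on $l$.
\end{proof}

Besides the Evans--Krylov theorem \cite[Theorem 17.14]{GT}, we rely on three known results. The first is from \cite{CNS}. The other two are from \cite[Sections 3 and 4]{CW}; see also \cite{T,W}.

\begin{thm}\label{cns}
In a ball $B$, the Dirichlet problem for $\sigma_k(D^2u)=f$, with smooth boundary data and $0<f\in C^\infty(\overline B)$, has a unique admissible solution $u\in C^\infty(\overline B)$.
\end{thm}

\begin{thm}\label{grad}
Let $u$ be a smooth admissible solution of $\sigma_k(D^2u)=f$ in $B_r(x)$, and let $|u|\le K$. Then $|Du(x)|\le C$, where $C$ depends only on $n,k,r,K$ and $\|f^{1/k}\|_{C^{0,1}}$. If $f$ is constant, then $|Du(x)|\le C(n,k)K/r$.
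\end{thm}

\begin{thm}\label{pog}
Let $\Omega\subset B_1$ be open, and let $u,\tilde w$ be smooth and admissible near $\overline\Omega$. Suppose that $u$ solves \eqref{eq}, that $\tilde w>u$ in $\Omega$, and that $\tilde w=u$ on $\partial\Omega$. Then
$$(\tilde w-u)^4|D^2u|\le C\quad\text{in }\Omega,$$
where $C$ depends only on $n,k,f_0$, $\|f\|_{C^{1,1}}$ and $\sup_\Omega(|u|+|\tilde w|+|Du|+|D\tilde w|)$.
\end{thm}

Finally, admissible solutions are limits of smooth ones.

\begin{prop}\label{approx}
Let $u\in C(\overline B_2)$ be an admissible solution of \eqref{eq} in $B_2$. Then $u$ is the uniform limit of smooth admissible solutions of $\sigma_k(D^2u_j)=f_j$, where $f_j\ge f_0$ and $\|f_j\|_{C^{1,1}}\le C(n)\|f\|_{C^{1,1}}$.
\end{prop}

\begin{proof}
Choose smooth $f_j\to f$ with these bounds, and smooth boundary data converging uniformly to $u|_{\partial B_2}$. Let $u_j$ be given by Theorem \ref{cns}. By the maximum principle the $u_j$ are uniformly bounded. Fix $\theta\in(0,1)$. For large $j$ we have $(1-\theta)^kf_j<f<(1+\theta)^kf_j$. Then Definition \ref{visc} shows that $u-(1+\theta)u_j$ has no interior minimum, and that $u-(1-\theta)u_j$ has no interior maximum. Hence $\limsup\|u-u_j\|_{L^\infty}\le C\theta$.
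\end{proof}

\section{The potential estimate}
In this section $u$ is a smooth admissible solution of \eqref{eq} in $B_2$. Let $w\in C^\infty(\overline B_1)$ be the admissible solution of
\begin{equation}\label{defw}
\begin{cases}\sigma_k(D^2w)=f_0/2&\text{in $B_1$}\\ w=u&\text{on $\partial B_1$,}\end{cases}
\end{equation}
and set $v=w-u$. We shall prove:

\begin{thm}\label{pot}
The function $v$ is positive in $B_1$, and for a universal constant $C$,
$$\int_{B_{3/4}}\frac{dx}{v}\le C.$$
\end{thm}

In particular $\sup_Ev\ge|E|/C$ for every measurable $E\subset B_{3/4}$ of positive measure. No bound for $\inf_{B_{1/2}}v$ can hold when $k\ge3$, since by Lemma \ref{point} below it would exclude singularities.

We first write down the linear equation for $v$ and collect some crude bounds.

\begin{lem}\label{lin}
There is a smooth positive definite matrix $a^{ij}$ in $B_1$ such that
\begin{equation}\label{lineq}
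a^{ij}v_{ij}=\partial_i(a^{ij}v_j)\le-f_0/2,\qquad\int_{B_{7/8}}\tr a\le C.
\end{equation}
Moreover, in $B_1$,
\begin{equation}\label{crude}
0<v\le C(1-|x|)^{1/2},\qquad|Du|\le C,\qquad|Dw|\le\frac{C}{1-|x|}.
\end{equation}
All the constants are universal.
\end{lem}

\begin{proof}
Define
$$a^{ij}=\int_0^1\sigma_k^{ij}\big(tD^2u+(1-t)D^2w\big)\,dt.$$
The functions $tu+(1-t)w$ are admissible. So by (F3) the matrix $a^{ij}$ is positive definite and divergence free. Also
$$a^{ij}v_{ij}=\sigma_k(D^2w)-\sigma_k(D^2u)\le-f_0/2.$$
Thus $v$ has no interior minimum, and $v>0$ in $B_1$.

Theorem \ref{grad} gives $|Du|\le C$ in $\overline B_1$. Let $h$ be the harmonic function in $B_1$ with the boundary values of $u$. These are Lipschitz, so $\|h\|_{C^{1/2}(\overline B_1)}\le C$. Since $w$ is subharmonic, $u\le w\le h$. This proves the first bound in \eqref{crude} and shows that $|w|\le C$. The bound for $Dw$ then follows from Theorem \ref{grad}.

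Finally, (F2) and (F3) give $\tr a\le n\,\sigma_{k-1}(D^2(u+w))$. We conclude by Proposition \ref{mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pot}]
Let $\eta\in C_c^\infty(B_{7/8})$ be equal to $1$ in $B_{3/4}$. Multiply \eqref{lineq} by $\eta^2/v$ and integrate by parts. By the Cauchy--Schwarz inequality for $a^{ij}$,
$$\frac{f_0}{2}\int\frac{\eta^2}{v}\le\int\Big(\frac{2\eta}{v}\,a^{ij}\eta_iv_j-\frac{\eta^2}{v^2}\,a^{ij}v_iv_j\Big)\le\int a^{ij}\eta_i\eta_j\le C\int_{B_{7/8}}\tr a.$$
The right-hand side is universally bounded.
\end{proof}

\section{$W^{2,1}$-estimate}
We now compare the potential estimate with an upper bound for the Hessian. In the first two lemmas $u$, $w$ and $v$ are smooth, as in Section 3.

The first lemma places the superlevel sets of $|D^2u|$ inside the sublevel sets of $v$. Since $Dw$ is not controlled near $\partial B_1$, we apply Theorem \ref{pog} to a convex combination of $u$ and $w$.

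\begin{lem}\label{point}
In $B_1$ one has $|D^2u|\le Cv^{-12}$, with $C$ universal.
\end{lem}

\begin{proof}
For $\delta\in(0,1)$ let $\Omega=\{v>\delta\}$ and
$$\tilde w=(1-\delta^2)u+\delta^2w-\delta^3.$$
Then $\tilde w$ is admissible, and $\tilde w-u=\delta^2(v-\delta)$. By \eqref{crude}, in $\Omega$ we have $1-|x|\ge c\delta^2$, and therefore $|D\tilde w|\le C$. Theorem \ref{pog} gives
$$\delta^8(v-\delta)^4|D^2u|\le C\quad\text{in }\Omega,$$
with $C$ independent of $\delta$. Let $C_1\ge1$ be a universal upper bound for $v$. At a given point $x\in B_1$ we take $\delta=v(x)/(2C_1)$, so that $v(x)-\delta\ge\delta$.
\end{proof}

\begin{lem}\label{llogl}
One has $\int_{B_{1/2}}|D^2u|\log(2+|D^2u|)\le C$, with $C$ universal.
\end{lem}

\begin{proof}
With $C_1$ as above, let $\ell=\log(eC_1/v)$, so that $1\le\ell\le C/v$. By Lemma \ref{point} and (F4),
$$|D^2u|\log(2+|D^2u|)\le C\ell\,\Delta u.$$
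Let $\eta\in C_c^\infty(B_{3/4})$ be nonnegative and equal to $1$ in $B_{1/2}$. By \eqref{crude}, $Du$ and $Dv$ are universally bounded in $B_{3/4}$. Hence
$$\int\eta\,\ell\,\Delta u=\int\eta\,\frac{Du\cdot Dv}{v}-\int\ell\,Du\cdot D\eta\le C\int_{B_{3/4}}\frac1v,$$
and Theorem \ref{pot} finishes the proof.
\end{proof}

Next we pass to the limit. Let $u_j$ be smooth admissible solutions in $B_2$ with right-hand sides $f_j\ge f_0$. Assume that $\|u_j\|_{L^\infty}$ and $\|f_j\|_{C^{1,1}}$ are bounded, and that $u_j$ converges locally uniformly to an admissible solution $u$. Define $w_j$ by \eqref{defw}, and put $v_j=w_j-u_j$. The comparison principle gives
$$\|w_i-w_j\|_{L^\infty(B_1)}\le\|u_i-u_j\|_{L^\infty(\partial B_1)}.$$
So $v_j$ converges uniformly in $\overline B_1$ to a function $v\ge0$. By \eqref{crude}, Theorem \ref{pot} and Fatou's lemma,
\begin{equation}\label{limit}
\|Dv\|_{L^\infty(B_{3/4})}+\int_{B_{3/4}}\frac{dx}{v}\le C.
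\end{equation}
We denote the zero set of the potential by
$$Z=\{x\in B_1:v(x)=0\}.$$
It satisfies the following maximum principle.

\begin{lem}\label{maxZ}
Let $\theta\in\{0,1\}$, let $z\in Z$, and let $\phi$ be $C^2$ near $z$. If the restriction of $\phi-\theta u$ to $Z$ has a local maximum at $z$, then $D^2\phi(z)\notin\Gamma_k$.
\end{lem}

\begin{proof}
Suppose that $D^2\phi(z)\in\Gamma_k$. We subtract $|x-z|^4$ and a constant from $\phi$. Then there is a small ball $B$ centered at $z$, with $\overline B\subset B_1$, such that $\phi$ is admissible in $B$, and $\phi-\theta u$ vanishes at $z$ and is negative on $Z\cap\partial B$.

For $\epsilon>0$, the function $\epsilon(\phi-\theta u)-v$ vanishes at $z$. On the compact set $\partial B\cap\{\phi-\theta u\ge0\}$, $v$ is bounded below by a positive constant. So if $\epsilon$ is small, $\epsilon(\phi-\theta u)-v<0$ on all of $\partial B$. Fix such an $\epsilon<1$ with $(1-\epsilon)^k>1/2$. For large $j$, the function
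$$\epsilon(\phi-\theta u_j)-v_j=(1-\epsilon\theta)u_j+\epsilon\phi-w_j$$
attains its maximum over $\overline B$ at an interior point. At that point $D^2w_j\ge(1-\epsilon\theta)D^2u_j+\epsilon D^2\phi$. By (F2) we get $f_0/2\ge(1-\epsilon)^kf_0$, a contradiction.
\end{proof}

\begin{lem}\label{ZS}
One has $Z=\Sigma\cap B_1$.
\end{lem}

\begin{proof}
Near a point where $v>0$, Lemma \ref{point} bounds $D^2u_j$ uniformly for large $j$. These Hessians then lie in a compact subset of $\Gamma_k$, on which $\sigma_k^{1/k}$ is concave and uniformly elliptic. By the Evans--Krylov theorem the $u_j$ are bounded in $C^{2,\alpha}$ near the point, which is therefore not in $\Sigma$.

Conversely, suppose that $u$ is $C^2$ near some $z\in Z$. Then $D^2u(z)\in\Gamma_k$ by Definition \ref{visc}. This contradicts Lemma \ref{maxZ} with $\theta=1$ and $\phi=u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
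Take $u_j$ from Proposition \ref{approx}. By Lemma \ref{llogl}, the sequence $D^2u_j$ is equi-integrable in $B_{1/2}$, so it converges weakly in $L^1(B_{1/2})$ to $D^2u$. Since $t\log(2+t)$ is convex and increasing for $t\ge0$, the bound of Lemma \ref{llogl} passes to the limit. This controls the first term in \eqref{mainest}.

Let $d(x)=\dist(x,\Sigma)$. If $x\in B_{1/2}$ and $d(x)<1/4$, then Lemma \ref{ZS} and \eqref{limit} give $v(x)\le Cd(x)$. Hence \eqref{limit} also controls the second term.

In particular $|\Sigma\cap B_{1/2}|=0$, and as $r\to0$,
$$|\{d<r\}\cap B_{1/2}|\le r\int_{\{d<r\}\cap B_{1/2}}\frac{dx}{d(x)}=o(r).$$
So a maximal $r$-separated subset of $\Sigma\cap B_{1/4}$ has $o(r^{1-n})$ points, and $\HH^{n-1}(\Sigma\cap B_{1/4})=0$. After rescaling, the same holds near every point of $B_2$.
\end{proof}

\section{Removable singularities}
Lemma \ref{maxZ} forces the singular set to spread in at least $n-k+1$ directions. To make this quantitative we prove an ABP-type lemma for functions defined on a closed set.

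\begin{lem}\label{abp}
Let $Y\subset\overline B_s(x_0)$ be compact with $x_0\in Y$, and let $g\in C(Y)$. Assume that
\begin{equation}\label{super}
\begin{gathered}
\text{if $\phi\in C^2$ and $(\phi-g)|_Y$ has a local maximum at $z\in Y\cap B_s(x_0)$,}\\
\text{then $D^2\phi(z)\notin\Gamma_k$.}
\end{gathered}
\end{equation}
Let $K>0$ be such that $g\ge g(x_0)-K$ on $Y$, and let $0<\epsilon\le1/4$. Then there is a probability measure $\mu$, concentrated on the set
$$\{z\in Y\cap B_s(x_0):g(z)\le g(x_0)+4\epsilon^2K\},$$
such that for all $x\in\R$ and $t>0$,
\begin{equation}\label{frost}
\mu(B_t(x))\le C(n,k)\,\epsilon^{-n}(t/s)^{n-k+1}.
\end{equation}
\end{lem}

\begin{proof}
Condition \eqref{super} is preserved by translations and dilations of $\R$, by adding constants to $g$, and by multiplying $g$ by positive constants. So we may assume that $x_0=0$, $s=1$, $g(0)=0$ and $K=1/8$. Put $G(z)=g(z)+|z|^2/2$, and define the convex function
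$$\Phi(y)=\max_{z\in Y}\big(z\cdot y-G(z)\big),\qquad y\in\R.$$
Let $A$ be the set of points of $B_\epsilon$ at which $\Phi$ is twice differentiable. It has full measure in $B_\epsilon$ by Alexandrov's theorem. For $y\in A$, the maximum is attained only at $z=D\Phi(y)$. Comparing $z$ with $0$, we find
$$g(z)+\tfrac12|z-y|^2\le\tfrac12|y|^2\le\tfrac12\epsilon^2=4\epsilon^2K.$$
Since $g\ge-1/8$, this gives $|z-y|^2\le5/16$, and so $|z|<1$. Let $\mu$ be the image under $D\Phi$ of normalized Lebesgue measure on $A$. Then $\mu$ is concentrated on the required set.

By (F1) there is $L=L(n,k)$ such that $L\Pi-2I\in\Gamma_k$ for every orthogonal projection $\Pi$ of rank $k$. We claim that for $y\in A$, at most $k-1$ eigenvalues of $D^2\Phi(y)$ are less than or equal to $1/L$.

If not, there is such a projection with $D^2\Phi(y)\le1/L$ on its range. Let $z=D\Phi(y)$. For $z+\xi\in Y$ put $y'=y+L\Pi\xi$. Then, as $\xi\to0$,
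$$\Phi(y')\le\Phi(y)+Lz\cdot\Pi\xi+\tfrac L2|\Pi\xi|^2+o(|\xi|^2).$$
Using $G(z)=z\cdot y-\Phi(y)$, we obtain
$$G(z+\xi)\ge(z+\xi)\cdot y'-\Phi(y')\ge G(z)+y\cdot\xi+\tfrac L2|\Pi\xi|^2-o(|\xi|^2).$$
Hence for small $\xi$ with $z+\xi\in Y$,
$$g(z+\xi)\ge g(z)+(y-z)\cdot\xi+\tfrac12(L\Pi-2I)\xi\cdot\xi.$$
This contradicts \eqref{super}, and the claim follows.

Now fix $x$ and $t$, and let $E=\{y\in A:D\Phi(y)\in B_t(x)\}$. The gradient of the convex function $\Psi(y)=\Phi(y)+t|y|^2/2$ maps $E$ into $B_{2t}(x)$. By the claim, $\det D^2\Psi\ge L^{-(n-k+1)}t^{k-1}$ on $E$. The absolutely continuous part of the Monge--Amp\`ere measure of $\Psi$ has density $\det D^2\Psi$, and therefore
$$L^{-(n-k+1)}t^{k-1}|E|\le\int_E\det D^2\Psi\le|B_{2t}(x)|.$$
Since $\mu(B_t(x))=|E|/|B_\epsilon|$, this proves \eqref{frost}.
\end{proof}

For the next lemma, $u\in C(\overline B_2)$ is an admissible solution, and $Z=\Sigma\cap B_1$ is as in Section 4. Fix a radial mollifier that is supported in $\overline B_1$ and positive in $B_1$. For $\delta<1/8$, let $u_\delta$ be the mollification of $u$ at scale $\delta$, and put
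$$b_\delta=u_\delta-u.$$
The set $\{M\in\Gamma_k:\sigma_k(M)\ge f_0\}$ is closed and convex. So Proposition \ref{approx} implies that in $B_1$,
\begin{equation}\label{moll}
D^2u_\delta\in\Gamma_k,\qquad\sigma_k(D^2u_\delta)\ge f_0.
\end{equation}

By Theorem \ref{main1}, $\Delta u$ is a nonnegative function in $L^1_{loc}(B_2)$. Let $m(x,t)=t^{2-n}\int_{B_t(x)}\Delta u$. The mean of $u$ over $\partial B_r(x)$ equals
$$u(x)+\frac{1}{|\partial B_1|}\int_0^rm(x,t)\frac{dt}{t}.$$
Averaging in $r$ gives
\begin{equation}\label{riesz}
0\le b_\delta(x)\le C\int_0^\delta m(x,t)\frac{dt}t.
\end{equation}
If $4\delta<1/8$, it also gives $b_{4\delta}(x)\ge c\int_\delta^{2\delta}m(x,t)\,dt/t\ge c\,m(x,\delta)$. Thus by (F4),
\begin{equation}\label{hess}
|D^2u_\delta(x)|\le\Delta u_\delta(x)\le C\delta^{-2}m(x,\delta)\le C\delta^{-2}b_{4\delta}(x).
\end{equation}

In $\R$, an $L^p$ bound for $\Delta u$ controls $b_\delta$ with the exponent $2-n/p$. The following lemma says that on the singular set, $n$ can be replaced by $k-1$.

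\begin{lem}\label{decay}
Let $p=k(k-1)/2$, and suppose that $\Delta u\in L^p(B_1)$. Then, as $\delta\to0$,
$$\sup_{Z\cap\overline B_{1/4}}b_\delta=o(\delta^{2-2/k}).$$
\end{lem}

\begin{proof}
Let $\omega(\delta)$ be the $L^p$ norm of $\Delta u$ over the $\delta$-neighborhood of $Z\cap\overline B_{1/2}$. This set is compact and has measure zero, so $\omega(\delta)\to0$. Put $\beta=(n-k+1)/p$.

Let $x_0$ be a maximum point of $(1/2-|x|)^\beta b_\delta(x)$ on $Z\cap\overline B_{1/2}$. We may assume that the maximum is positive. Set
$$H=b_\delta(x_0),\qquad s=\tfrac12(1/2-|x_0|),\qquad Y=Z\cap\overline B_s(x_0).$$
Then $b_\delta\le2^\beta H$ on $Y$.

The function $g=-b_\delta$ satisfies \eqref{super}. Indeed, $\phi-g=(\phi+u_\delta)-u$. So at a local maximum, Lemma \ref{maxZ} gives $D^2\phi+D^2u_\del\notin\Gamma_k$, and then $D^2\phi\notin\Gamma_k$ by \eqref{moll}. We apply Lemma \ref{abp} with $K=2^\beta H$ and $\epsilon^2=2^{-\beta-4}$. This produces a probability measure $\mu$ on $Y\cap\{b_\delta\ge H/2\}$ with $\mu(B_t(x))\le C(t/s)^{n-k+1}$.

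For $t\le\delta$, the function $x\mapsto\mu(B_t(x))$ vanishes outside the $\delta$-neighborhood of $Y$. Its integral is $|B_t|$, and its supremum is at most $C(t/s)^{n-k+1}$. Hence its norm in the dual space $L^{p'}$ is at most $Cs^{-\beta}t^{n-(k-1)/p}$. Since $(k-1)/p=2/k$, the Fubini theorem and H\"older's inequality give
$$\int m(z,t)\,d\mu(z)=t^{2-n}\int\Delta u(x)\,\mu(B_t(x))\,dx\le Cs^{-\beta}t^{2-2/k}\omega(\delta).$$
By \eqref{riesz},
$$\frac H2\le\int b_\delta\,d\mu\le Cs^{-\beta}\delta^{2-2/k}\omega(\delta).$$
Thus $(1/2-|x|)^\beta b_\delta(x)\le(2s)^\beta H\le C\delta^{2-2/k}\omega(\delta)$ on $Z\cap\overline B_{1/2}$, which proves the lemma.
\end{proof}

We are ready to prove the second main result.

\begin{proof}[Proof of Theorem \ref{main2}]
(a) After rescaling we may assume that $x_0=0$ and $s=2$. By Lemma \ref{ZS}, $0\in Z$. By Lemma \ref{maxZ} with $\theta=0$, the function $g=0$ satisfies \eqref{super} on $Y=Z\cap\overline B_{1/2}$. Lemma \ref{abp}, with $K=1$ and $\epsilon=1/4$, gives a probability measure on $Y$ with $\mu(B_t(x))\le C(n,k)t^{n-k+1}$. Summing over any cover of $Y$ by balls, we obtain $\HH^{n-k+1}(Y)\ge c(n,k)$.

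(b) Suppose that $\Sigma\ne\emptyset$. After rescaling, $u$ is a solution near $\overline B_2$ and $0\in Z$. Let $\tau=\delta^{2-2/k}$, and consider
$$(u_\delta-\tau|x|^2)-u=b_\delta-\tau|x|^2\qquad\text{on }Z\cap\overline B_{1/4}.$$
This function is nonnegative at $0$. By Lemma \ref{decay}, it is negative on $Z\cap\partial B_{1/4}$ when $\delta$ is small. So it attains its maximum at some $z\in Z\cap B_{1/4}$. With $M=D^2u_\delta(z)$, Lemma \ref{maxZ} gives
\begin{equation}\label{out}
M-2\tau I\notin\Gamma_k.
\end{equation}

On the other hand, $M\in\Gamma_k$ and $\sigma_k(M)\ge f_0$ by \eqref{moll}. Also $|M|=o(\delta^{-2/k})$, by \eqref{hess} and Lemma \ref{decay}. Since $\tau=\delta^{2(k-1)/k}$, we have $\tau|M|^{k-1}=o(1)$. Therefore, for $0\le t\le2\tau$,
$$\sigma_k(M-tI)\ge f_0-C\tau(|M|+\tau)^{k-1}=f_0-o(1).$$
For small $\delta$, then, the segment from $M$ to $M-2\tau I$ lies in $\{\sigma_k>0\}$. By (F1) it lies in $\Gamma_k$, which contradicts \eqref{out}.
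\end{proof}

It remains to deduce the corollaries.

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
If $k=2$ and $\Sigma\neq\emptyset$, then Theorem \ref{main2}(a) gives $\HH^{n-1}(\Sigma)>0$. This is excluded by Theorem \ref{main1}. So $\Sigma=\emptyset$ when $k=2$.

Suppose that one of the Hessian estimates fails. Then there are smooth admissible solutions $u_j$ in $B_2$, with right-hand sides $f_j$, for which the stated quantities are bounded and $\|D^2u_j\|_{L^\infty(B_{1/2})}\to\infty$. By Theorem \ref{grad}, along a subsequence $u_j\to u$ and $f_j\to f$ locally uniformly, and $u$ is an admissible solution of \eqref{eq}.

The limit $u$ has no singular points. For $k=2$ we have just proved this. For $k\ge3$ the exponent $p=k(k-1)/2$ is larger than $1$, so $\Delta u\in L^p(B_2)$ by weak compactness, and Theorem \ref{main2}(b) applies. By Lemma \ref{ZS}, $v=\lim v_j$ is then positive on $\overline B_{1/2}$. Now Lemma \ref{point} bounds $D^2u_j$ in $B_{1/2}$ uniformly for large $j$, a contradiction.
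\end{proof}

\begin{thebibliography}{CNS}

\bibitem[BD]{BD} Z. B\l ocki and S. Dinew, \textit{A local regularity of the complex Monge--Amp\`ere equation}, Math. Ann. 351 (2011), 411--416.

\bibitem[CNS]{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \textit{The Dirichlet problem for nonlinear second order elliptic equations, III: Functions of the eigenvalues of the Hessian}, Acta Math. 155 (1985), 261--301.

\bibitem[CT]{CT} N. Chaudhuri and N. S. Trudinger, \textit{An Alexsandrov type theorem for $k$-convex functions}, Bull. Austral. Math. Soc. 71 (2005), 305--314.

\bibitem[CW]{CW} K.-S. Chou and X.-J. Wang, \textit{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. 54 (2001), 1029--1064.

\bibitem[CM]{CM} T. Collins and C. Mooney, \textit{Dimension of the minimum set for the real and complex Monge--Amp\`ere equations in critical Sobolev spaces}, Anal. PDE 10 (2017), 2031--2041.

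\bibitem[E]{E} L. C. Evans, \textit{Some estimates for nondivergence structure, second order elliptic equations}, Trans. Amer. Math. Soc. 287 (1985), 701--712.

\bibitem[FS]{FS} E. B. Fabes and D. W. Stroock, \textit{The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. 51 (1984), 997--1016.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \textit{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[H]{H} X. Hu, \textit{Sharp Hausdorff bounds for the interior singular set of convex $k$-Hessian solutions}, arXiv:2607.28988.

\bibitem[L]{L} F.-H. Lin, \textit{Second derivative $L^p$-estimates for elliptic equations of nondivergent type}, Proc. Amer. Math. Soc. 96 (1986), 447--451.

\bibitem[M1]{M1} C. Mooney, \textit{Partial regularity for singular solutions to the Monge--Amp\`ere equation}, Comm. Pure Appl. Math. 68 (2015), 1066--1084.

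\bibitem[M2]{M2} C. Mooney, \textit{$W^{2,1}$ estimate for singular solutions to the Monge--Amp\`ere equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 14 (2015), 1283--1303.

\bibitem[M3]{M3} C. Mooney, \textit{Strict $2$-convexity of convex solutions to the quadratic Hessian equation}, Proc. Amer. Math. Soc. 149 (2021), 2473--2477.

\bibitem[Mo]{Mo} J. Moser, \textit{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. 14 (1961), 577--591.

\bibitem[P]{P} A. V. Pogorelov, \textit{The Minkowski multidimensional problem}, Winston, Washington, 1978.

\bibitem[Sa]{Sa} M. Santilli, \textit{Normal bundle and Almgren's geometric inequality for singular varieties of bounded mean curvature}, Bull. Math. Sci. 10 (2020).

\bibitem[S]{S} O. Savin, \textit{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem[SY]{SY} R. Shankar and Y. Yuan, \textit{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. 201 (2025), 489--513.

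\bibitem[T]{T} N. S. Trudinger, \textit{Weak solutions of Hessian equations}, Comm. Partial Differential Equations 22 (1997), 1251--1261.

\bibitem[TW]{TW} N. S. Trudinger and X.-J. Wang, \textit{Hessian measures II}, Ann. of Math. 150 (1999), 579--604.

\bibitem[U1]{U1} J. Urbas, \textit{On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. 39 (1990), 355--382.

\bibitem[U2]{U2} J. Urbas, \textit{Some interior regularity results for solutions of Hessian equations}, Calc. Var. Partial Differential Equations 11 (2000), 1--31.

\bibitem[U3]{U3} J. Urbas, \textit{An interior second derivative bound for solutions of Hessian equations}, Calc. Var. Partial Differential Equations 12 (2001), 417--431.

\bibitem[W]{W} X.-J. Wang, \textit{The $k$-Hessian equation}, in Geometric Analysis and PDEs, Lecture Notes in Math. 1977, Springer, 2009, 177--252.

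\bibitem[WY]{WY} M. Warren and Y. Yuan, \textit{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. 62 (2009), 305--321.

\bibitem[Y]{Y} H. Yu, \textit{$W^{\sigma,\epsilon}$-estimates for nonlocal elliptic equations}, arXiv preprint, 2016.

\end{thebibliography}

\end{document}
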